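\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{q.e.d.}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Zp}{\overline{\mathbb Z}[1/p]}
\newcommand{\sG}{\mathsf G}

\title{Endo-parameters of classical groups and the wild local Langlands correspondence}
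\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a symplectic, special orthogonal or unitary group over a $p$-adic field, with $p$ odd. Type theory attaches an endo-parameter to an irreducible representation of $G$. The local Langlands correspondence attaches to it a representation of the wild inertia group and finitely many signs. We prove that these two invariants determine each other, as conjectured by Kurinczuk, Skodlerack and Stevens; even orthogonal groups are treated up to the outer automorphism. No tameness is assumed, and the representation of the wild inertia group is given explicitly. It follows that the blocks of $G$ over $\Zp$ are classified by enhanced wild parameters, and that the correspondence preserves depth for every odd $p$.
\end{abstract}

\section{Introduction}

This article concerns the arithmetic meaning of the invariants that type theory attaches to representations of $p$-adic classical groups. Broussous and Stevens \cite{BS09} and Skodlerack \cite{Sko13} embedded the building of the centralizer of a Lie algebra element $\beta$ into the building of a classical group $G$, compatibly with the Moy--Prasad filtrations. The semisimple characters attached to $\beta$ can be moved between the points of the image. This underlies Stevens's construction of the cuspidal representations \cite{Ste08}, and the classification of semisimple characters up to intertwining by Kurinczuk, Skodlerack and Stevens \cite{KSS21}. The classes are called endo-parameters, and every irreducible representation of $G$ has exactly one.

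For $\GL_N$ the ramification theorem of Bushnell and Henniart \cite{BH03} says that the endo-parameter is equivalent to the restriction of the Langlands parameter to the wild inertia group. For classical groups this cannot hold, since one $L$-packet may meet several endo-parameters. The \emph{wild local Langlands conjecture} of \cite{KSS21} predicts that it does hold for enhanced parameters. The closest earlier results are the following. Blondel, Henniart and Stevens \cite{BHS18} determined the wild part of the parameter, without the enhancement, for cuspidal representations of symplectic groups. Dat and Fintzen \cite{DF26} parametrized the blocks over $\Zp$ which are reached by Yu's tame construction. Ganapathy and Varma \cite{GV17} and Oi \cite{Oi23} compared depths for large $p$.

Let $G$ be a symplectic, special orthogonal or unitary group, not necessarily quasi-split, over a finite extension of $\mathbb Q_p$ with $p\neq2$. An irreducible representation $\pi$ has an $N$-dimensional parameter $\varphi$ and a character $\chi$ of the component group of $\varphi$. Let $\rho(\pi)$ be the restriction of $\varphi$ to the wild inertia group. Sorting the constituents of $\varphi$ by their wild restrictions gives a decomposition $\varphi=\bigoplus_c\varphi_c$. The value of $\chi$ on the element which is $-1$ on a self-dual summand $\varphi_c$ and $1$ on the others is a sign $\chi_c(\pi)$. We prove the conjecture in the following form.
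\begin{enumerate}
\item[(a)] The representation $\rho(\pi)$ is the one which the ramification theorem for $\GL_N$ attaches to the square of the endo-parameter of $\pi$ (Theorem \ref{thmRam}).
\item[(b)] Two irreducible representations of pure inner forms of $G$ have the same endo-parameter if and only if they have the same $\rho$ and the same signs $\chi_c$ (Theorem \ref{thmMain}).
\end{enumerate}

The signs are the main difficulty. We handle them without computing a transfer factor or a reducibility point. Consider the part of the Plancherel formula of $G$ on which $\rho$ and the signs have prescribed values. We show that this distribution vanishes on the compact elements which are not topologically unipotent. For this we prove a $p$-adic form of Brauer's block orthogonality, apply it to twisted $\GL_N$, and carry the result to $G$ by endoscopic transfer. It complements Dat's theorem that central idempotents are supported on compact elements \cite{Dat03}.

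Next we show that the support condition forces the prescribed set of representations to be a union of endo-parameters. For general finite groups the analogous implication is the subject of a conjecture of Harada \cite{Har81}; here it follows from the vanishing of the Steinberg character on non-trivial unipotent elements. Then (a) needs to be checked for only one representation with a given endo-parameter, and we do so by integrating a twisted character against a semisimple character. That step adapts the test functions of \cite{GV17,Oi23} and Stevens's use of the Glauberman correspondence \cite{Ste05}. A count finishes the proof of (b).

We use the local Langlands correspondence of Arthur, Mok and their successors as it is stated in \S\ref{secLLC}. Its proof relies on the twisted weighted fundamental lemma; see \cite{AGIKMS}. For even orthogonal groups it is a correspondence up to the outer automorphism, and so are our results. We do not treat quaternionic forms or fields of positive characteristic, and we do not give a closed formula for the signs.

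The notation is fixed in \S\ref{secNot}, and the results that we quote are collected in \S\ref{secEndo} and \S\ref{secLLC}. Block orthogonality is proved in \S\ref{secBlock} and applied in \S\ref{secSupp}. In \S\ref{secConst} we show that $\rho$ and the signs depend only on the endo-parameter. Statement (a) is proved in \S\ref{secRam}, and (b) and its consequences in \S\ref{secMain}.

\section{Notation}\label{secNot}

Let $k_0$ be a finite extension of $\mathbb Q_p$, with $p$ odd, and let $k|k_0$ have degree one or two. We write $W$ for the Weil group of $k$ and $P$ for its wild inertia subgroup. A star denotes the dual of a representation, or its conjugate dual if $k\neq k_0$, and ``self-dual'' is meant accordingly.

Let $(V,h)$ be a non-degenerate $\varepsilon$-hermitian space over $k$, with $\varepsilon=1$ if $k\ne k_0$. Let $G=G(V)$ be the group of rational points of the identity component of its isometry group. We put
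\[
N=\begin{cases}\dim V+1&\text{if $G$ is symplectic,}\\ \dim V-1&\text{if $G$ is odd orthogonal,}\\ \dim V&\text{if $G$ is even orthogonal or unitary.}\end{cases}
\]
The \emph{pure inner forms} of $G$ are indexed by the spaces of the same kind and dimension as $V$, and of the same discriminant in the orthogonal case.

Representations are smooth and complex unless we say otherwise. We denote by $\Irr(G)$ the set of irreducible representations modulo conjugation by isometries of $V$, and by $\Theta_\pi$ the average of the characters in the orbit $\pi$. This convention matters only for even orthogonal groups. For these we tacitly average test functions over the outer automorphism before taking transfers or stable orbital integrals.

Parabolic induction from $\GL_r(k)\times G(V')$ is written $\tau\rtimes\pi'$. We call $\pi$ \emph{cuspidal} if it is not a subquotient of such a representation with $r\geq1$. Thus the split group $\SO_2$ has no cuspidal representations, and every cuspidal representation has positive Plancherel measure.

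An element $g$ of a $p$-adic group is \emph{compact} if it lies in a compact subgroup. It then has, for each prime $\ell\neq p$, an $\ell$-part $g_\ell$ of finite order in the closure of $\langle g\rangle$. It is \emph{topologically unipotent} if all $g_\ell$ are trivial. Let $\Omega(G)$ be the set of compact elements which are not topologically unipotent. An element lies in $\Omega(G)$ if and only if its eigenvalues are units, not all congruent to $1$. So $\Omega(G)$ is open, closed and a union of stable classes.

\section{Endo-parameters}\label{secEndo}

The endo-classes $c$ of simple characters over $k$ have a degree, and there is a trivial class $c=0$ of degree one. Duality gives an involution $c\mapsto c^*$. Since $p$ is odd, squaring simple characters gives a bijection $c\mapsto c^2$ which preserves degrees and commutes with duality \cite{BHS18}. An \emph{endo-parameter for $\GL_n(k)$} is a formal sum $\fe=\sum m_c[c]$ with $m_c\geq0$ and $\sum m_c\deg c=n$. Both operations extend additively.

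\begin{theorem}[\cite{KSS21,HKSS}, {\cite[8.2]{BH03}}]\label{thmGL}\
\begin{enumerate}
\item An irreducible representation $\Pi$ of $\GL_n(k)$ contains a semisimple character, and all the semisimple characters it contains have the same endo-parameter $\fe(\Pi)$. The central idempotent which cuts out a given endo-parameter is defined over $\Zp$.
\item There is a bijection from the endo-classes to the $W$-orbits of irreducible representations of $P$ with the following property. If $\Phi(c)$ denotes the sum over the orbit attached to $c$, and $\Phi$ is extended additively, then the parameter of $\Pi$ restricts to $\Phi(\fe(\Pi))$ on $P$. We have $\Phi(0)=1$ and $\Phi(c^*)=\Phi(c)^*$.
\end{enumerate}
\end{theorem}

A self-dual semisimple character $\vartheta$ of $G$ is a character of a pro-$p$ group $H^1=H^1(\beta,\Lambda)$. Here $\beta$ lies in the Lie algebra of $G$, the algebra $k[\beta]$ is a product of fields, and $\Lambda$ is a self-dual lattice sequence stable under the integers of $k[\beta]$. Thus $\Lambda$ comes from the building of the centralizer of $\beta$ \cite{BS09,Sko13}. The character $\vartheta$ is the restriction of a semisimple character $\tilde\vartheta$ of a subgroup $\tilde H^1$ of $\GL(V)$ which is invariant under the involution defined by $h$.

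Fix a representative of every endo-class. By \cite[\S9]{KSS21} an \emph{endo-parameter $\ft$ for $V$} is then given by the following data, almost all of them zero:
\begin{itemize}
\item for each $c=c^*$, an isometry class of $\varepsilon$-hermitian spaces $V_c$, of some dimension $m_c$, over a field with involution $E_c$ of degree $\deg c$ over $k$;
\item for each pair $c\neq c^*$, a multiplicity $m_c=m_{c^*}$.
\end{itemize}
The orthogonal sum of the transfers of the $V_c$ to $k$ and of a hyperbolic space for the pairs has to be isometric to $V$. For $c=0$ the field $E_c$ is $k$. For $c\neq0$ the involution of $E_c$ is non-trivial, so there are exactly two choices for $V_c$ in each positive dimension.

The \emph{lift} of $\ft$ is $\tilde\ft=\sum m_c[c]$; it is the endo-parameter of $\tilde\vartheta$. An endo-parameter $\fe$ for $\GL_r(k)$ defines a hyperbolic endo-parameter $\Hyp(\fe)$ with lift $\fe+\fe^*$. We call $\ft$ \emph{anisotropic} if it has no non-zero hyperbolic summand. By Witt's theorem $\ft=\ft_{\rm an}\perp\Hyp(\fe)$, where the anisotropic part $\ft_{\rm an}$ and $\fe+\fe^*$ are uniquely determined.

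\begin{theorem}[\cite{Ste05,Dat09,KSS21,HKSS}]\label{thmEP}\
\begin{enumerate}
\item The endo-parameters for $V$ classify the self-dual semisimple characters up to intertwining by isometries. Replacing $\Lambda$ by another lattice sequence for the same $\beta$, and $\vartheta$ by its transfer, does not change the endo-parameter. Every $\pi\in\Irr(G)$ contains such a character, and hence has an endo-parameter $\ft(\pi)$.
\item If $\pi$ is a subquotient of $\tau\rtimes\pi'$, with $\tau$ irreducible and $\fe(\tau)=\fe^2$, then $\ft(\pi)=\ft(\pi')\perp\Hyp(\fe)$.
\item The endo-parameters for $V$ index the blocks of the category of smooth $\Zp$-representations of $G$, modulo conjugation by isometries.
\end{enumerate}
\end{theorem}

\begin{remark}[{\cite[\S5]{Ste08}}]\label{remRes}
Let $V=V'\oplus L$ be a decomposition into $k[\beta]$-stable subspaces which splits $\Lambda$, with $\beta L=0$. Then $\tilde H^1$ has an Iwahori decomposition with respect to $\GL(V')\times\GL(L)$, and $\tilde\vartheta$ is trivial on the two unipotent factors and on $\tilde H^1\cap\GL(L)$. Its restriction to $\tilde H^1\cap\GL(V')$ is a semisimple character for $(\beta|_{V'},\Lambda\cap V')$. Only the component at $c=0$ of the endo-parameter changes, by the removal of $L$.
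\end{remark}

\begin{theorem}[{\cite[\S\S3, 4, 6, 7]{Ste08}, \cite[Appendix A]{MS14}}]\label{thmCusp}\
\begin{enumerate}
\item A cuspidal representation $\pi$ contains a self-dual semisimple character $\vartheta$ for which there are compact open subgroups $H^1\subseteq J^1\trianglelefteq J$ and a representation $\kappa$ of $J$ with the following properties.
\begin{enumerate}
\item The group $J^1$ is pro-$p$, and $\kappa|_{J^1}$ is its unique irreducible representation containing $\vartheta$.
\item The quotient $\sG=J/J^1$ is a finite reductive group whose identity component $\sG^0$ has index a power of two. The group $\sG^0$ is a torus if and only if $\ft(\pi)$ is anisotropic.
\item Let $\tau$ be an irreducible representation of $\sG$. If $\tau|_{\sG^0}$ is cuspidal, then $\kappa\otimes\tau$ induces compactly to an irreducible cuspidal representation. If it is not, then no cuspidal representation contains $\kappa\otimes\tau$.
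\end{enumerate}
\item If $\ft$ involves only self-dual classes, and $V_0$ is not an orthogonal hyperbolic plane, then $\ft$ is the endo-parameter of a cuspidal representation.
\end{enumerate}
\end{theorem}

\section{Langlands parameters}\label{secLLC}

A parameter for $G$ is an isomorphism class of self-dual $N$-dimensional representations $\varphi$ of $W\times\SL_2(\mathbb C)$ which come from $L$-homomorphisms. It is symplectic if $G$ is odd orthogonal, of sign $(-1)^{N-1}$ if $G$ is unitary, and otherwise orthogonal with prescribed determinant. Let $A_\varphi$ be the component group of its centralizer in the dual group. A parameter is \emph{discrete} if it is a sum of distinct irreducible representations of its own sign. Then $A_\varphi$ is the group of sign changes of the summands, restricted to determinant one in the orthogonal case. We choose the quasi-split forms and their Whittaker data compatibly along Witt towers.

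\begin{theorem}[\cite{Art13,Mok15,KMSW,MR18,Ish24}]\label{thmLLC}
There is a bijection $\pi\mapsto(\varphi_\pi,\chi_\pi)$ from the disjoint union of the sets $\Irr(G)$, over the pure inner forms, to the set of pairs consisting of a parameter $\varphi$ and a character of $A_\varphi$. Cuspidal representations have discrete parameters. For tempered $\varphi$ put $S_\varphi=\sum\Theta_\pi$, summed over the $\pi\in\Irr(G)$ with parameter $\varphi$.
\begin{enumerate}
\item The stable orbital integrals of $f\in C_c^\infty(G)$ vanish if and only if all $S_\varphi(f)$ vanish. On matching regular elements of two pure inner forms the functions $S_\varphi$ agree up to the Kottwitz signs.
\item Let $\varphi=\varphi_1\oplus\varphi_2$ be tempered, with both summands of the same sign as $\varphi$ and with $\dim\varphi_1$ even if $k=k_0$. Put $s=-1\oplus1$. The associated endoscopic group $H=H_1\times H_2$ is a product of quasi-split classical groups. It depends only on $\dim\varphi_1$ and, for orthogonal $\varphi$, on $\det\varphi_1$. There are unitary characters $\nu_i$, depending only on these data, such that $\nu_i\varphi_i$ is a parameter for $H_i$, and the transfer $f\mapsto f^H$ satisfies
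\[
(S_{\nu_1\varphi_1}\otimes S_{\nu_2\varphi_2})(f^H)=\pm\sum_{\varphi_\pi=\varphi}\chi_\pi(s)\Theta_\pi(f),
\]
with a sign independent of $\varphi$. Matching elements have the same eigenvalues, apart from $1$.
\end{enumerate}
\end{theorem}

Write $\varphi=\bigoplus_c\varphi_c$, where $\varphi_c|_P$ is a multiple of $\Phi(c)$. Let $\mathcal C$ be the set of self-dual endo-classes, with $0$ removed if $G$ is symplectic. If $k=k_0$ and $c\in\mathcal C$, then $\dim\varphi_c$ is even, because a group of odd order has no non-trivial self-dual irreducible representation. So for $c\in\mathcal C$ the element $s_c$ which is $-1$ on $\varphi_c$ and $1$ on the other summands defines a class in $A_\varphi$.

\begin{definition}
The \emph{enhanced wild parameter} of $\pi$ is $w(\pi)=(\rho(\pi),(\chi_c(\pi))_{c\in\mathcal C})$, where $\rho(\pi)=\varphi_\pi|_P$ and $\chi_c(\pi)=\chi_\pi(s_c)$.
\end{definition}

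\begin{remark}
The centralizer of $\rho(\pi)$ in the dual group is a product of general linear groups and at most one classical group. The Weil group acts on its centre, and the component group of the fixed points is generated by the $s_c$. Hence $w(\pi)$ is the extended wild inertial parameter of \cite{KSS21}, taken here for all pure inner forms at once.
\end{remark}

\begin{proposition}\label{propInd}
If $\pi$ is a subquotient of $\tau\rtimes\pi'$, with $\tau$ irreducible, then
\[
\rho(\pi)=\rho(\pi')\oplus\Phi(\fe(\tau)+\fe(\tau)^*)\quad\text{and}\quad\chi_c(\pi)=\chi_c(\pi')\ \text{ for all }c\in\mathcal C.
\]
\end{proposition}

\begin{proof}
It is enough to show that $w(\pi)$ is computed from the cuspidal support of $\pi$ by this rule. The passage from $\pi$ to its Langlands datum, and from a tempered representation to the discrete series inducing it, removes summands $\sigma\oplus\sigma^*$ from $\varphi_\pi$ and restricts $\chi_\pi$. On such a summand $s_c$ lies in a central torus of the dual Levi subgroup, so the signs do not change.

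Now let $\pi$ be a non-cuspidal discrete series. By \cite{Moe07,Moe14,Xu17} it embeds into some $\tau\rtimes\pi'$, where $\pi'$ is a discrete series whose enhanced parameter arises by one of three operations. Here $[a]$ is the $a$-dimensional representation of $\SL_2(\mathbb C)$.
\begin{itemize}
\item A summand $\sigma\otimes[a]$ is replaced by $\sigma\otimes[b]$, $b<a$, with the same sign.
\item Two summands $\sigma\otimes[a]$ and $\sigma\otimes[b]$ of equal sign are deleted.
\item A summand $\sigma\otimes[a]$ with $a$ even and sign $+1$ is deleted.
\end{itemize}
The cuspidal support of $\tau$ consists of unramified twists of the representation with parameter $\sigma$. No operation changes the product of the signs of the summands of a given $\varphi_c$, which is $\chi_c$.
\end{proof}

Let $\tilde G$ be the non-trivial coset of $\GL_N(k)\rtimes\langle\theta_0\rangle$, where $\theta_0$ is the pinned (conjugate) inverse transpose. We identify $\tilde G$ with the set of non-degenerate sesquilinear forms $B$ on $k^N$. The centralizer of $B$ is its isometry group, and its square is $(-1)^{N+1}B\,{}^t\bar B^{-1}$. An element $\gamma\in G$ \emph{matches} $\delta\in\tilde G$ if it has the same eigenvalues as $\delta^2$, apart from $1$. Weyl discriminants are denoted by $D$.

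\begin{theorem}[{\cite[2.1.2, 2.2.1]{Art13}, \cite[3.1.1, 3.2.1]{Mok15}}]\label{thmTw}
Let $G$ be quasi-split and not the split $\SO_2$. For tempered $\varphi$, let $\tilde\Pi_\varphi$ be the Whittaker-normalized extension to $\tilde G$ of the representation $\Pi_\varphi$ of $\GL_N(k)$.
\begin{enumerate}
\item Every $f\in C_c^\infty(G)$ is a transfer of some $\tilde f\in C_c^\infty(\tilde G)$, and then $S_\varphi(f)=\tr\tilde\Pi_\varphi(\tilde f)$.
\item The twisted character is a locally integrable function \cite{Clo87}. For matching strongly regular elements,
\[
|D(\delta)|^{1/2}\,\Theta_{\tilde\Pi_\varphi}(\delta)=\Delta(\delta)\,|D(\gamma)|^{1/2}S_\varphi(\gamma).
\]
The factor $\Delta$ is non-zero. It is constant unless $G$ is even orthogonal, and in that case it depends only on the isometry class of the symmetric part of the form $\delta$ \cite{Wal10,Li13}.
\end{enumerate}
\end{theorem}

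The last result that we quote is the Plancherel formula predicted in \cite{HII08}. It combines the formal degree formula \cite{ILM17,BP21,BP25} with the formula for Harish-Chandra's $\mu$-function \cite[2.3.1]{Art13}, \cite[3.3.1]{Mok15}. It passes to inner forms by stable transfer \cite{Kot88}. Write a tempered parameter as $\varphi=\varphi'\oplus\bigoplus_{i=1}^r(\tau_i\oplus\tau_i^*)$, where $\varphi'$ is discrete with $a$ irreducible summands and the $\tau_i$ are irreducible.

\begin{theorem}\label{thmPl}
For a suitable Haar measure, $f(1)=\int S_\varphi(f)\,d\mu_G(\varphi)$, with
\[
d\mu_G(\varphi)=\frac{|\gamma^*(0,\Ad\circ\varphi)|}{2^{a+r}\,r!}\,d\tau_1\cdots d\tau_r .
\]
Here $\gamma^*$ is the leading coefficient at $0$ of the adjoint gamma factor. The measure $d\tau$ on irreducible tempered representations of $W\times\SL_2(\mathbb C)$ depends only on $k|k_0$, and it is invariant under twisting by unitary characters.
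\end{theorem}

\section{Block orthogonality}\label{secBlock}

In this section $G^+$ is the group of rational points of any linear algebraic group over $k_0$ with reductive identity component, and $G$ is the group of rational points of that component. A strongly regular element of $G^+$ has a closed $G$-conjugacy class and a diagonalizable centralizer in $G$.

\begin{theorem}\label{thmBlock}
Let $z$ be a $G^+$-invariant central idempotent of the category of smooth $\Zp$-representations of $G$. Let $\delta\in G^+$ be compact and strongly regular, and let $f\in C_c^\infty(G\delta)$. Suppose that every $g$ in the support of $f$ is compact and admits a prime $\ell\neq p$ such that $g_\ell$ is not $G$-conjugate to $\delta_\ell$. Then the orbital integral of $z*f$ at $\delta$ vanishes.
\end{theorem}

\begin{proof}
Cut the support into finitely many pieces, each contained in a compact open subgroup. This reduces us to $f=1_{Kg}$, where $K$ is an open pro-$p$ subgroup of $G$ normalized by $g$. Fix $\ell$ for $g$ and a primitive $\ell$th root of unity $\zeta$, and give $K$ volume one. The function $e=z*1_K$ is compactly supported, $K$-bi-invariant, idempotent and invariant under conjugation by $g$. Let $R\subset\Zp$ be the ring generated by $1/p$, $\zeta$ and the values of $e$. It is a noetherian domain in which $1-\zeta$ is not a unit.

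Step 1: We write the orbital integral as a twisted trace. Choose a discrete, torsion-free and cocompact subgroup $\Gamma$ of the centralizer of $\delta$ in $G$. It acts freely on $X=G/K$ and commutes with the permutation $\sigma(xK)=\delta xg^{-1}K$. Let $\mathcal A$ be the ring of $\Gamma$-invariant $X\times X$ matrices $a$ over $R$ for which $a(x,y)$ vanishes unless $x^{-1}y$ lies in a compact set depending on $a$. Put
\[
a^\sigma(x,y)=a(\sigma^{-1}x,\sigma^{-1}y),\qquad \tr_\sigma(a)=\sum_{x\in\Gamma\backslash X}a(x,\sigma x).
\]
The sum is finite, because the map $x\mapsto x^{-1}\delta x$ is proper on $\Gamma\backslash G$. For the same reason the sum of $a(x,y)b(y,\sigma x)$ over $\Gamma\backslash(X\times X)$ is finite. Summing it in the two possible orders gives
\begin{equation}\label{eqTr}
\tr_\sigma(ab)=\tr_\sigma(ba^\sigma).
\end{equation}
The matrix $\mathbf e(x,y)=e(x^{-1}y)$ is an idempotent of $\mathcal A$ with $\mathbf e^\sigma=\mathbf e$. Since $(z*f)(y)=e(yg^{-1})$, the orbital integral is a multiple of $\tr_\sigma(\mathbf e)$.

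Step 2: No orbit of $\sigma$ on $\Gamma\backslash X$ has finite length $m$ prime to $\ell$. Otherwise $x^{-1}\gamma\delta^mx\in Kg^m$ for some $x\in G$ and $\gamma\in\Gamma$. Then $\gamma\delta^m$ is compact, so $\gamma$ is compact and therefore trivial. The $\ell$-parts of $x^{-1}\delta^mx$ and $g^m$ lie in the same coset of $K$. They generate Sylow $\ell$-subgroups of $K\langle g_\ell\rangle$, so they are $K$-conjugate. Thus $\delta_\ell^m$ is conjugate to $g_\ell^m$, and hence $\delta_\ell$ to $g_\ell$, contrary to the choice of $\ell$.

Step 3: By Step 2 there is a $\Gamma$-invariant function $Z:X\to\langle\zeta\rangle$ with $Z(\sigma x)=\zeta Z(x)$. View it as a diagonal matrix and put $a=\mathbf eZ\mathbf e$. Then $a^\sigma=\zeta^{-1}a$. With $a^0=\mathbf e$, equation (\ref{eqTr}) gives, for $n\geq1$,
\[
\tr_\sigma(a^n)=\tr_\sigma(a^{n-1}a^\sigma)=\zeta^{-1}\tr_\sigma(a^n),
\]
so that $\tr_\sigma(a^n)=0$. Consequently $\tr_\sigma(\mathbf e)=\tr_\sigma((\mathbf e-a)^n)$ for all $n\geq 1$. But $\mathbf e-a=\mathbf e(1-Z)\mathbf e$ lies in $(1-\zeta)\mathcal A$. Hence $\tr_\sigma(\mathbf e)$ lies in $\bigcap_n(1-\zeta)^nR$, which is zero.
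\end{proof}

\section{The support of the wild projectors}\label{secSupp}

We return to classical groups. Let $\rho$ be the restriction to $P$ of a parameter for $G$.

\begin{proposition}\label{propStable}
If $G$ is quasi-split and $f\in C_c^\infty(\Omega(G))$, then
\[
\int_{\varphi|_P=\rho}S_\varphi(f)\,d\mu_G(\varphi)=0.
\]
\end{proposition}

\begin{proof}
For the split group $\SO_2=k^\times$ this is Fourier inversion. In the other cases $f$ is a transfer of some $\tilde f$. Multiply $\tilde f$ by the characteristic function of the open, closed and invariant set of those $g\in\tilde G$ with $g^2\in\Omega(\GL_N(k))$. This does not change the transfer, so we may assume that $\tilde f$ is supported in that set.

Let $z$ be the central idempotent of $\GL_N(k)$ which cuts out the representations with wild parameter $\rho$. It is defined over $\Zp$ by Theorem \ref{thmGL}, and it is invariant under $\theta_0$. Every $g$ in the support of $\tilde f$ is compact and has $g_\ell^2\neq1$ for some $\ell\neq p$. If $\delta^2$ is topologically unipotent, then $\delta_\ell^2=1$ for all $\ell\neq p$. By Theorem \ref{thmBlock} the orbital integrals of $z*\tilde f$ vanish at all such strongly regular $\delta$.

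Let $f'$ be a transfer of $z*\tilde f$. Its restriction to the topologically unipotent set has vanishing stable orbital integrals. Theorems \ref{thmLLC} and \ref{thmPl}, applied to this restriction, give $f'(1)=0$. On the other hand $S_\varphi(f')$ equals $S_\varphi(f)$ if $\varphi|_P=\rho$ and is zero otherwise. So $f'(1)$ is the integral in question.
\end{proof}

Now let $G$ be any pure inner form, with Plancherel measure $d\pi$.

\begin{proposition}\label{propSupp}
Let $w$ be an enhanced wild parameter and $f\in C_c^\infty(\Omega(G))$. Then
\[
\int_{w(\pi)=w}\Theta_\pi(f)\,d\pi=0 .
\]
\end{proposition}

\begin{proof}
Let $\rho$ be the first component of $w$. Only finitely many $c$ occur in $\rho$. By Fourier inversion on the group of signs it is enough to prove that
\begin{equation}\label{eqS}
\int_{\varphi|_P=\rho}\ \sum_{\varphi_\pi=\varphi}\chi_\pi(s)\Theta_\pi(f)\,d\mu_G(\varphi)=0
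\end{equation}
for $s=\prod_{c\in I}s_c$, where $I$ is any finite subset of $\mathcal C$, possibly empty.

Write $\varphi=\varphi_1\oplus\varphi_2$ with $\varphi_1=\bigoplus_{c\in I}\varphi_c$. For orthogonal parameters, divide the domain of integration into finitely many parts according to $\det\varphi_1$. We treat one part. It has one endoscopic group $H=H_1\times H_2$. The map $\varphi\mapsto(\nu_1\varphi_1,\nu_2\varphi_2)$ identifies it with a product $Y_1\times Y_2$, where $Y_i$ is the set of all tempered parameters for $H_i$ with a certain fixed restriction to $P$.

We claim that $\mu_G$ is a constant multiple of $\mu_{H_1}\otimes\mu_{H_2}$ on $Y_1\times Y_2$. The parameters $\varphi_1$ and $\varphi_2$ have no constituents in common, so the factor $2^{-a-r}(r!)^{-1}d\tau_1\cdots d\tau_r$ of Theorem \ref{thmPl} is multiplicative. The adjoint representation of $\varphi$ is the sum of the two adjoint representations for the $H_i$ and of the representation $Q$ induced from $\varphi_1\otimes\varphi_2^*$ to $k_0$. As $\Hom_P(\varphi_2,\varphi_1)=0$, there are no $P$-fixed vectors in $Q$. Its $L$-factor is therefore $1$, and its Artin conductor is the sum of its dimension and its Swan conductor. Both depend only on $\rho$ and $I$. Since $Q$ is tempered, $|\gamma(0,Q)|$ is determined by the conductor and the dimension. This proves the claim.

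By Theorem \ref{thmLLC} our part of (\ref{eqS}) is thus a multiple of
\[
\int_{Y_1\times Y_2}(S_{\psi_1}\otimes S_{\psi_2})(f^H)\,d\mu_{H_1}(\psi_1)\,d\mu_{H_2}(\psi_2).
\]
Matching elements have the same eigenvalues apart from $1$, so we may take $f^H$ supported in $\Omega(H)$. It is then a sum of functions $f_1\otimes f_2$ in which at least one $f_i$ is supported in $\Omega(H_i)$. Proposition \ref{propStable} shows that the integral vanishes.
\end{proof}

\section{Constancy on an endo-parameter}\label{secConst}

Let $\vartheta$, $J$, $\kappa$ and $\sG$ be as in Theorem \ref{thmCusp}. Choose an irreducible representation $\St$ of $\sG$ which contains the Steinberg representation of $\sG^0$.

\begin{lemma}\label{lemSt}
Suppose that all irreducible representations of $G$ containing $\kappa\otimes\St$ have the same enhanced wild parameter $w$. Then every cuspidal representation containing $\vartheta$ has enhanced wild parameter $w$.
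\end{lemma}

\begin{proof}
For a finite-dimensional representation $\lambda$ of $J$ put
\[
m(\lambda)=\int_{w(\pi)\neq w}\dim\Hom_J(\lambda,\pi)\,d\pi ,
\]
the integral being over irreducible representations rather than their orbits. Up to the factor $\vol(J)$, this is the value of the distribution $f\mapsto f(1)-\int_{w(\pi)=w}\Theta_\pi(f)\,d\pi$ on the complex conjugate of the character of $\lambda$, extended by zero. By Proposition \ref{propSupp} this distribution vanishes on $\Omega(G)$. So $m(\lambda)$ depends only, and linearly, on the restriction of the character of $\lambda$ to the topologically unipotent elements of $J$.

These elements map to $p$-elements of $\sG$, which lie in $\sG^0$. The Steinberg representation is invariant under $\sG$, so $\St|_{\sG^0}$ is a multiple of it, and its character vanishes on the non-trivial $p$-elements. The same holds for the regular representation $\mathbb C[\sG]$. Hence $m(\kappa\otimes\mathbb C[\sG])$ is a multiple of $m(\kappa\otimes\St)$, which is zero by assumption.

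Now $\kappa\otimes\mathbb C[\sG]$ is induced from $\kappa|_{J^1}$, so it maps non-trivially to every representation which contains $\vartheta$. A cuspidal representation has positive Plancherel measure. If it contains $\vartheta$, it therefore cannot lie in the domain of integration.
\end{proof}

\begin{theorem}\label{thmConst}
The enhanced wild parameter $w(\pi)$ depends only on $\ft(\pi)$.
\end{theorem}

\begin{proof}
We use induction on $\dim V$, the case of the trivial group being clear. Fix an endo-parameter $\ft=\ft_{\rm an}\perp\Hyp(\fe)$.

Case 1: $\fe\neq0$. Fix a representation $\pi_{\rm an}$ with endo-parameter $\ft_{\rm an}$. Let $\pi$ be a non-cuspidal representation with endo-parameter $\ft$, say a subquotient of $\tau\rtimes\pi'$. By Theorem \ref{thmEP} the anisotropic part of $\ft(\pi')$ is $\ft_{\rm an}$, so $\ft(\pi')$ is also the endo-parameter of the subquotients of some $\tau'\rtimes\pi_{\rm an}$. These have the enhanced wild parameter $w(\pi')$, by induction. Two applications of Proposition \ref{propInd} give
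\[
\rho(\pi)=\rho(\pi_{\rm an})\oplus\Phi((\fe+\fe^*)^2),\qquad\chi_c(\pi)=\chi_c(\pi_{\rm an}).
\]
So all non-cuspidal representations with endo-parameter $\ft$ have the same enhanced wild parameter $w$.

Now let $\pi$ be cuspidal with endo-parameter $\ft$, and take the data of Theorem \ref{thmCusp}. The group $\sG^0$ is not a torus, so $\St$ is not cuspidal. The irreducible representations containing $\kappa\otimes\St$ are therefore non-cuspidal, and they have endo-parameter $\ft$. Lemma \ref{lemSt} gives $w(\pi)=w$.

Case 2: $\fe=0$. All representations with endo-parameter $\ft$ are cuspidal, by Theorem \ref{thmEP}. Let $\pi$ and $\pi'$ be two of them, and let $\vartheta$ and $\vartheta'$ be given by Theorem \ref{thmCusp}. Here $\sG^0$ is a torus, so exactly one irreducible representation contains $\kappa\otimes\St$. By Lemma \ref{lemSt} the map $w$ is constant on the representations containing $\vartheta$, and likewise on those containing $\vartheta'$.

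After conjugating $\vartheta'$ by an isometry, the two characters intertwine in $G$. Then there is a non-zero element $e_\vartheta*f*e_{\vartheta'}$ of the Hecke algebra, where $e_\vartheta$ and $e_{\vartheta'}$ are their idempotents. It acts non-trivially on some irreducible representation, and this representation contains both characters. Hence $w(\pi)=w(\pi')$.
\end{proof}

We write $w(\ft)$ for the common value.

\section{The ramification theorem}\label{secRam}

\begin{lemma}\label{lemCoprime}
Let $K$ be a pro-$p$ subgroup of a $p$-adic group, normalized by an element $\theta$ whose order is a power of two, and let $K^\theta$ be the centralizer of $\theta$ in $K$. The map
\[
K\times K^\theta\to K\theta,\qquad(y,x)\mapsto y\,x\theta\,y^{-1},
\]
is surjective and carries the Haar probability measure to the Haar probability measure.
\end{lemma}

\begin{proof}
Suppose first that $K$ is a finite $p$-group. An element of $K\theta$ is uniquely a commuting product of a $p$-element and a $2$-element. The latter lies in $K\theta$, so it is $K$-conjugate to $\theta$ by Sylow's theorem. Hence every fibre has $|K^\theta|$ elements. The general case follows by passing to finite quotients, since the orders are coprime and so $K^\theta$ maps onto the fixed points of each quotient.
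\end{proof}

\begin{theorem}\label{thmRam}
Let $\pi\in\Irr(G)$ have endo-parameter $\ft$, and put $\fe=\tilde\ft+(N-\dim V)[0]$. Then
\[
\varphi_\pi|_P\cong\Phi(\fe^2).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thmConst} it is enough to prove this for one representation with endo-parameter $\ft$. For the split $\SO_2$ it follows from Theorem \ref{thmEP} and Proposition \ref{propInd}, so we exclude that group.

Step 1: We construct the following objects:
\begin{itemize}
\item a self-dual semisimple character $\vartheta$ of $H^1\subset G$ with endo-parameter $\ft$;
\item an element $t\in G$ with $t^2=1$ which normalizes $\vartheta$, with connected centralizer $C$;
\item a form $\theta\in\tilde G$ with connected centralizer $C$, and a $\theta$-invariant semisimple character $\vartheta'$ of a subgroup $H'\subset\GL_N(k)$, with endo-parameter $\fe$.
\end{itemize}
They will satisfy $(H')^\theta=H^1\cap C$, and $\vartheta'$ and $\vartheta$ will agree on this group, which we call $H_C$.

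Case 1.1: $G$ is unitary or even orthogonal. Take any $\vartheta$, and put $\theta=h$, $t=(-1)^{N+1}$ and $\vartheta'=\tilde\vartheta$. Here $C=G$.

Case 1.2: $G$ is odd orthogonal. The space $V_0$ has odd dimension, so it contains an anisotropic line $L$. Write $V=V'\perp L$ and choose $\Lambda$ split by this decomposition. Let $\theta=h|_{V'}$ and $t=-1_{V'}\oplus1_L$, and let $\vartheta'$ be the restriction of $\tilde\vartheta$ to $\GL(V')$, as in Remark \ref{remRes}. The element $t$ fixes $\beta$ and $\Lambda$, so it normalizes $\vartheta$. Here $C=\SO(V')$.

Case 1.3: $G$ is symplectic. Take a character with endo-parameter $\ft\perp\Hyp([0])$ on $V\perp(L\oplus L^*)$, where $L$ and $L^*$ are dual isotropic lines killed by $\beta$. Choose its lattice sequence split by the three summands, and self-dual on $L$ for a symmetric form $h_L$. Let $\vartheta$ be its restriction to $G$, and let $\vartheta'$ be the restriction of its lift to $\GL(V\oplus L)$. Put $\theta=h\oplus h_L$ and $t=-1$. Then $\theta$ preserves $\beta$ and the lattice sequence, hence $H'$. It preserves $\vartheta'$ by the Iwahori decomposition in Remark \ref{remRes}. Here $C=G$.

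In all three cases $\theta^4=1$. For $x\in H_C$ we have $(x\theta)^2=\theta^2x^2$, so that $x\theta$ matches $tx^2$.

Step 2: There is a constant $b\neq0$ such that, for every tempered $\varphi$ and almost all $x\in H_C$,
\begin{equation}\label{eqChar}
\Theta_{\tilde\Pi_\varphi}(x\theta)=b\,S_\varphi(tx^2).
\end{equation}
We apply Theorem \ref{thmTw}, and Theorem \ref{thmLLC} if $G$ is not quasi-split. Outside the Lie algebra of $C$, the eigenvalues of $\Ad(x\theta)$ and of $\Ad(tx^2)$ are congruent to non-trivial fourth roots of unity. As $p$ is odd, it follows that $|D(x\theta)|=|D_C(x)|=|D_C(x^2)|=|D(tx^2)|$.

It remains to see that $\Delta(x\theta)$ is constant in the even orthogonal case. The symmetric part of the form $x\theta$ is $h(\cdot,y\,\cdot)$ with $y=(x+x^{-1})/2$. The operator $y$ is self-adjoint and topologically unipotent, so it has a self-adjoint square root. Hence the symmetric part is isometric to $h$.

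Step 3: Let $f$ be the function supported on $H^1t$ with $f(yt)=\vartheta(y)^{-1}/\vol(H^1)$. Let $\tilde f$ be the function supported on $H'\theta$ with $\tilde f(y\theta)=\vartheta'(y)^{-2}/\vol(H')$. They are invariant under conjugation by $H^1$ and $H'$ respectively. Squaring is a measure-preserving bijection of $H_C$. Lemma \ref{lemCoprime}, used for $\theta$ and for $t$, and (\ref{eqChar}) give
\[
\tr\tilde\Pi_\varphi(\tilde f)=\int_{H_C}\Theta_{\tilde\Pi_\varphi}(x\theta)\vartheta(x)^{-2}dx=b\int_{H_C}S_\varphi(tx)\vartheta(x)^{-1}dx=b\,S_\varphi(f).
\]
Suppose that $S_\varphi(f)\neq0$. Then some representation $\pi$ of $G$ with parameter $\varphi$ contains $\vartheta$, and $\Pi_\varphi$ contains $(\vartheta')^2$. So $\ft(\pi)=\ft$ and $\fe(\Pi_\varphi)=\fe^2$, and Theorem \ref{thmGL} gives $\varphi|_P\cong\Phi(\fe^2)$.

Step 4: Some $S_\varphi(f)$ is non-zero. Otherwise the stable orbital integrals of $f$ vanish, by Theorem \ref{thmLLC}. Let $f_C$ be the function on $C$ which is $\vartheta^{-1}$ on $H_C$ and zero elsewhere. We claim that its stable orbital integrals vanish too. If $t$ is central this is clear, because $f$ is a multiple of a translate of $f_C$.

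In Case 1.2 let $x\in C$ be topologically unipotent, with $tx$ strongly regular. Suppose that $g^{-1}txg\in H^1t$. By Lemma \ref{lemCoprime} and the uniqueness of $2$-parts, $g$ lies in $G_tH^1$, where $G_t\cong\operatorname{O}(V')$ is the full centralizer of $t$. So the orbital integral of $f$ at $tx$ is a fixed non-zero multiple of the $G_t$-orbital integral of $f_C$ at $x$. Moreover, the only classes in the stable class of $tx$ which can meet $H^1t$ are those of the elements $tx'$, with $x'\in C$ having the same characteristic polynomial as $x$. They correspond bijectively to the $G_t$-classes of such $x'$. Summing over them proves the claim.

Theorems \ref{thmLLC} and \ref{thmPl} for $C$ now give $f_C(1)=0$, which is false.
\end{proof}

\section{The wild correspondence}\label{secMain}

\begin{theorem}\label{thmMain}
The map $\ft\mapsto w(\ft)$ is a bijection from the endo-parameters of the pure inner forms of $G$ to the restrictions to wild inertia of their enhanced Langlands parameters. It is the only map which satisfies $w(\ft(\pi))=w(\pi)$ for all $\pi$.
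\end{theorem}

\begin{proof}
The map exists by Theorem \ref{thmConst}. It is unique because every endo-parameter occurs in a representation, and it is surjective by Theorem \ref{thmLLC}.

Suppose that $w(\ft)=w(\ft')$. Squaring and $\Phi$ are injective, so $\ft$ and $\ft'$ have the same lift by Theorem \ref{thmRam}. Remove the classes $c\neq c^*$ from both, and add $\Hyp(2[0])$ to both. By Theorem \ref{thmEP} and Proposition \ref{propInd} the enhanced wild parameters remain equal. By Witt cancellation it is enough to prove that the new endo-parameters are equal. So we may assume that only self-dual classes occur and that $\dim V_0\geq4$.

Let $X$ be the set of endo-parameters with lift $\tilde\ft$, taken over all pure inner forms. Let $r$ be the number of classes in $\mathcal C$ which occur in $\tilde\ft$. For $c\neq0$ there are two choices for $V_c$. Once these are made, the dimension of $V_0$ is fixed, and in the orthogonal case so is its discriminant. This leaves one choice for $V_0$ if $G$ is symplectic and at most two otherwise. Hence $|X|\leq2^r$.

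By Theorem \ref{thmCusp} there is a cuspidal representation with endo-parameter $\ft$. Its parameter $\varphi$ is discrete. By Theorem \ref{thmRam} there are exactly $r$ classes $c\in\mathcal C$ with $\varphi_c\neq0$. The corresponding $s_c$ change the signs of disjoint non-empty sets of summands, so they are independent in $A_\varphi$. Thus the representations of the pure inner forms with parameter $\varphi$ have $2^r$ different enhanced wild parameters. Their endo-parameters lie in $X$, again by Theorem \ref{thmRam}. So $w$ takes at least $2^r$ values on $X$. It is therefore injective on $X$, and $\ft=\ft'$.
\end{proof}

Together with Theorem \ref{thmEP}, this describes the blocks in terms of Langlands parameters.

\begin{corollary}
The blocks of smooth $\Zp$-representations of the pure inner forms of $G$, modulo conjugation by isometries, are in bijection with the enhanced wild parameters. A complex irreducible representation $\pi$ belongs to the block indexed by $w(\pi)$.
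\end{corollary}

For the last statement we normalize all filtrations by the valuation of $k$.

\begin{corollary}
The depth of $\pi\in\Irr(G)$ is equal to the depth of $\varphi_\pi$.
\end{corollary}

\begin{proof}
Let $\vartheta$ be a self-dual semisimple character in $\pi$. If $\beta=0$, then $\pi$ has depth zero and $\varphi_\pi$ is trivial on $P$ by Theorem \ref{thmRam}. Otherwise let $d>0$ be the depth of the underlying stratum. The stratum is fundamental, and its lattice filtration is a Moy--Prasad filtration \cite{Lem09}. So $\vartheta$ restricts to an unrefined minimal $K$-type of depth $d$, and $\pi$ has depth $d$ \cite{MP94}.

The same holds for $\tilde\vartheta^2$, so the largest depth of a class in $\tilde\ft(\pi)^2$ is $d$. By Theorem \ref{thmRam}, the representation of $\GL_N(k)$ with parameter $\varphi_\pi$ has the same non-trivial classes, and hence depth $d$. The correspondence for $\GL_N(k)$ preserves depth \cite{ABPS16}.
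\end{proof}

\end{document}
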